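\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\allowdisplaybreaks
\newcommand{\rd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Cascades for the Inelastic Boltzmann Equation]{Stationary Energy Cascades and Well-Posedness for the Inelastic Boltzmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The unforced homogeneous inelastic Boltzmann equation is studied for hard spheres and cutoff hard potentials. The stationary states with power-law tails predicted by Ben-Naim and Machta are shown to exist, and every stationary state other than a Dirac mass is shown to have the predicted tail. The tail is governed by an exponent $p\in(1,2)$, which is also the exact threshold for the Cauchy problem: a solution exists if and only if the initial moment of order $p$ is finite, and it is unique once the flux of this moment from infinite velocities is prescribed. The equation is treated as a semilinear perturbation of a linear fragmentation equation.
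\end{abstract}

\maketitle

\section{Introduction}

The inelastic Boltzmann equation
\begin{equation}\label{BE}
\partial_t f_t=Q(f_t)\,,\quad t>0\,,\qquad f_t|_{t=0}=f_0\,,
\end{equation}
where $\la Q(f),\varphi\ra:=\frac12\la f\otimes f,A\varphi\ra$ with
\begin{gather*}
A\varphi(v,v_*):=|z|^\gamma\int_{\Sp}\big[\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*)\big]\,b\Big(\frac{|z\cdot n|}{|z|}\Big)\,\rd n\,,\\
z:=v-v_*\,,\qquad v':=v-\kappa(z\cdot n)n\,,\qquad v_*':=v_*+\kappa(z\cdot n)n\,,\qquad \kappa:=\frac{1+e}{2}\,,
\end{gather*}
governs the distribution $f_t$ of the velocities $v\in\R^d$ in a spatially homogeneous granular gas. Collisions conserve mass and momentum, and they destroy kinetic energy since the restitution coefficient $e$ is less than one. Hard spheres correspond to $\gamma=1$ and $b(\mu)$ proportional to $\mu$. We refer to \cite{Vil06} for a survey and to \cite{GPV04,MMR06,MM06} for the Cauchy problem and the cooling of the gas.

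As \eqref{BE} contains no heating term, one might expect Dirac masses to be its only stationary states. In 2005, Ben-Naim and Machta \cite{BM05,BMM05} predicted otherwise. A very fast particle sees the rest of the gas as being at rest, and each of its collisions replaces it by two slower, but still fast, particles. The linear equation for this cascade has a power-law solution, and they argued that it is the tail of a stationary solution to \eqref{BE}, fed by energy arriving from infinite velocities. Simulations support the prediction \cite{BM05,KMB10}. For Maxwell molecules ($\gamma=0$), heavy-tailed stationary states can be obtained by Fourier transform, see \cite{BCG09,BLM15}. This tool is lost when $\gamma>0$, and we know of no proof in that case. Our first aim is to prove the prediction for all $\gamma\in(0,1]$ and $e\in[0,1)$. Our second aim is to determine all initial values for which \eqref{BE} can be solved, along with all the corresponding solutions.

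The method is borrowed from the work of Lauren\c{c}ot and Walker \cite{LW21} on the coagulation-fragmentation equation with size diffusion. They place fragmentation in the linear part of a semilinear problem. The bilinear term then uses up less than a full power of the breakup rate, and the linear part makes this loss integrable in time. Their global bounds come from a moment weight which is altered at small sizes, and from an iteration on the order of the moment. Equation \eqref{BE} has no linear part, but the cascade supplies one, since collisions with a particle at rest define a fragmentation operator $\cF$ with breakup rate $|v|^\gamma$. We show that $Q-\cF$ is subordinate to $\cF$ in the above sense, provided it acts on Lipschitz test functions.

\subsection*{Notation and Assumptions}

We assume throughout that
\begin{equation}\label{H}
d\ge2\,,\qquad 0<\gamma\le1\,,\qquad 0\le e<1\,,\qquad b\ge0\,,\qquad \int_{\Sp}b(|n_1|)\,\rd n=1\,.
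\end{equation}
For $\mu\in[0,1]$ and $r\ge0$, we put
\[
\alpha(\mu):=\sqrt{1-\kappa(2-\kappa)\mu^2}\,,\qquad \beta(\mu):=\kappa\mu\,,\qquad \Lambda(r):=\int_{\Sp}\big[(\alpha^r+\beta^r)\,b\big](|n_1|)\,\rd n\,.
\]
A particle of unit speed hitting a particle at rest produces the speeds $\alpha$ and $\beta$. The function $\Lambda$ is decreasing, and $\alpha^2+\beta^2<1<\alpha+\beta$ on $(0,1)$. Hence there is a unique $p$ with
\begin{equation}\label{p}
\Lambda(p)=1\,,\qquad p\in(1,2)\,,
\end{equation}
and we set $\Gamma:=-\Lambda'(p)>0$. In the theory of fragmentation, $p$ is called the Malthusian exponent \cite{BG04}. The loss of energy is expressed by
\begin{equation}\label{diss}
A|\cdot|^2(v,v_*)=-(1-\Lambda(2))\,|z|^{2+\gamma}\,.
\end{equation}

Let $\mathcal{P}$ be the set of probability measures on $\R^d$, $M_r(f):=\la f,|\cdot|^r\ra$, $\la v\ra:=(1+|v|^2)^{1/2}$, and $B_R:=\{|v|\le R\}$. We denote by $|\nabla\varphi|(v)$ the local Lipschitz constant of $\varphi$ at $v$, and by $X$ the space of locally Lipschitz functions for which
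\[
\|\varphi\|_X:=\max\Big\{\sup\frac{|\varphi|}{W}\,,\ \sup\frac{|\nabla\varphi|}{\la v\ra}\Big\}\,,\qquad W(v):=2|v|+2|v|^p-|v|^{(1+p)/2}\,,
\]
is finite. Note that $|v|+|v|^p\le W(v)\le 2(|v|+|v|^p)$ and that functions in $X$ vanish at the origin. We set $\mathrm{dist}(f,g):=\sup\{\la f-g,\varphi\ra:\|\varphi\|_X\le1\}$.

A \emph{weak solution} to \eqref{BE} is a narrowly continuous map $f:[0,\infty)\to\mathcal{P}$ such that $M_1(f_t)$ is locally bounded and
\begin{equation}\label{weak}
\la f_t,\varphi\ra=\la f_0,\varphi\ra+\int_0^t\la Q(f_s),\varphi\ra\,\rd s\,,\qquad t\ge0\,,\quad\varphi\in C_b(\R^d)\,.
\end{equation}
Its \emph{flux} is the defect in the balance of the moment of order $p$, namely
\begin{equation}\label{flux}
\Theta(t):=M_p(f_t)-M_p(f_0)-\frac12\int_0^t\la f_s\otimes f_s,A|\cdot|^p\ra\,\rd s\,.
\end{equation}
By Proposition~\ref{P1} below, all terms in \eqref{flux} are finite and $\Theta$ is non-decreasing and left-continuous. For a stationary solution $f_t\equiv F$ we have $\Theta(t)=Jt$, and we call the number $J\ge0$ the flux of $F$.

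\begin{theorem}[{\bf Stationary Cascades}]\label{T1}
Assume \eqref{H}.

\smallskip\noindent{\bf (a) Existence:} For each $J>0$, there is an isotropic stationary solution to \eqref{BE} with flux $J$.

\smallskip\noindent{\bf (b) Tail:} Let $F$ be any stationary solution to \eqref{BE} which is not a Dirac mass. Then $F$ has a density, its flux $J$ is positive, and
\begin{equation}\label{tail}
\lim_{R\to\infty}R^{p+\gamma}\int g\Big(\frac vR\Big)\,F(\rd v)=\frac{J}{\Gamma|\Sp|}\int\frac{g(v)}{|v|^{d+\gamma+p}}\,\rd v\,,\qquad g\in C_c(\R^d\setminus\{0\})\,.
\end{equation}
Moreover, $R^{p+\gamma}F(\{|v|>R\})\to J/((p+\gamma)\Gamma)$ as $R\to\infty$.
\end{theorem}

The exponent $d+\gamma+p$ is the one predicted in \cite{BM05,BMM05}. Part~(b) does not assume isotropy, so the tail is isotropic whether or not $F$ is.

\begin{remark}
For hard spheres in dimension three, \eqref{p} reads
\[
\frac{1-(1-\kappa)^{p+2}}{1-(1-\kappa)^2}+\kappa^p=1+\frac p2\,,
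\]
which gives $d+\gamma+p\approx5.2337$ when $e=0$. Since $2<p+1<3$, these stationary states have a finite energy and an infinite rate of dissipation.
\end{remark}

The same exponent rules the Cauchy problem.

\begin{theorem}[{\bf Well-Posedness}]\label{T2}
Assume \eqref{H} and let $f_0\in\mathcal{P}$.

\smallskip\noindent{\bf (a) Threshold:} There is a weak solution to \eqref{BE} if and only if $M_p(f_0)<\infty$.

\smallskip\noindent{\bf (b) Uniqueness:} If $M_p(f_0)<\infty$ and $\Theta:[0,\infty)\to[0,\infty)$ is non-decreasing and left-continuous with $\Theta(0)=0$, then \eqref{BE} has exactly one weak solution with flux $\Theta$.

\smallskip\noindent{\bf (c) Continuous Dependence:} Two weak solutions $f$ and $g$ with fluxes $\Theta_f$ and $\Theta_g$ satisfy
\begin{equation}\label{stab}
\mathrm{dist}(f_t,g_t)\le C_T\big(\mathrm{dist}(f_0,g_0)+\mathrm{Var}_{[0,t]}(\Theta_f-\Theta_g)\big)\,,\qquad t\in[0,T]\,.
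\end{equation}
Besides the coefficients, $C_T$ depends only on $T$ and on an upper bound for $M_p(f_0)+M_p(g_0)+\Theta_f(T)+\Theta_g(T)$.

\smallskip\noindent{\bf (d) Haff's Law:} There are $c,C>0$ such that, if $f_0\neq\delta_0$ has mean zero and $M_p(f_0)<\infty$, then the solution with zero flux satisfies
\[
\big(M_1(f_0)^{-\gamma}+Ct\big)^{-2/\gamma}\le M_2(f_t)\le\big(M_2(f_0)^{-\gamma/2}+ct\big)^{-2/\gamma}\,,\qquad t>0\,,
\]
where $M_2(f_0)=\infty$ is allowed.
\end{theorem}

We add some comments on these results and on earlier work.

\medskip\noindent{\bf (i)} The existence results we know of for $\gamma>0$ require a finite initial energy, and uniqueness for hard spheres is obtained in \cite{GPV04,MMR06} for densities with a finite third moment. A weak solution with $M_{p+\gamma}(f)\in L_{1,loc}([0,\infty))$ has zero flux, by \eqref{FPhi} and \eqref{fluxlim}, so that Theorem~\ref{T2} covers the usual cooling solutions. Haff's law is proved in \cite{MM06} for densities in some $L_q$ with $q>1$, in \cite{AL13} under finite entropy or weak inelasticity, and in \cite{ABCL18} for measures in dimension one.

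\medskip\noindent{\bf (ii)} For elastic collisions, $p=2$ and $\Theta$ is the gain of energy. Solutions with $\Theta\ne0$ were constructed in that case by Lu and Wennberg \cite{LuW02}, and the condition $M_2(f_t)\le M_2(f_0)$ restores uniqueness \cite{MW99,LM12}. It fails to do so for inelastic hard spheres: if $f_0$ is a stationary cascade, then both the constant solution and the solution with zero flux satisfy it.

\medskip\noindent{\bf (iii)} Stationary solutions carrying a constant flux are also known for Smoluchowski's coagulation equation \cite{FLNV21}. In the proof of \eqref{stab}, the use of a backward linearized equation follows Norris \cite{Nor16}, the comparison of two collisions by a rotation goes back to Tanaka \cite{Tan78}, and the absorption of error terms by a dissipative weight is close in spirit to \cite{Hey20}.

\medskip\noindent{\bf (iv)} We do not prove that the stationary solution with given mean and flux is unique, nor that it is stable.

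\medskip

Section~\ref{S2} is devoted to the splitting of $Q$ and Section~\ref{S3} to the flux. Theorems~\ref{T1} and~\ref{T2} are proved in Sections~\ref{S4} and~\ref{S5}. Unless indicated otherwise, $c$ and $C$ are positive constants depending only on $d$, $\gamma$, $e$, and $b$.

\section{The Semilinear Structure}\label{S2}

\subsection{Fragmentation \& Remainder}

For $z\ne0$, let $\nu_z$ be the law of $(y_1,y_2)=(z-\kappa(z\cdot n)n,\kappa(z\cdot n)n)$ under $b(|z\cdot n|/|z|)\rd n$, and let $\nu_0$ be the Dirac mass at $(0,0)$. Then $|y_1|=\alpha|z|$, $|y_2|=\beta|z|$, and $A\varphi=|z|^\gamma\Delta\varphi$ with
\[
\Delta\varphi(v,v_*):=\int\big[\varphi(v_*+y_1)+\varphi(v_*+y_2)-\varphi(v)-\varphi(v_*)\big]\,\nu_z(\rd y)\,.
\]
By a similarity we mean a non-negative multiple $S$ of an orthogonal map. It sends $\nu_z$ to $\nu_{Sz}$. Rotating in a plane containing $z\ne0$ and $\tilde z$, we find a similarity such that
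\begin{equation}\label{sim}
Sz=\tilde z\,,\qquad\|S-I\|=|\tilde z-z|/|z|\,.
\end{equation}
In particular, $A\varphi$ is continuous when $\varphi$ is.

For $N\in[1,\infty]$, we set $k_N(r):=\min\{r,N\}^\gamma$. Since $k_N$ is non-decreasing and $k_N(r)/r$ is non-increasing,
\begin{equation}\label{kN}
|k_N(\tilde r)-k_N(r)|\le k_N(r)\,|\tilde r-r|/r\,,\qquad r>0\,,\quad\tilde r\ge0\,.
\end{equation}
We define $A_N\varphi:=k_N(|z|)\Delta\varphi$, the corresponding collision operator $Q_N$, and
\[
\cF_N\varphi(v):=A_N\varphi(v,0)\,,\qquad\cK_N\varphi(v,v_*):=A_N\varphi(v,v_*)-\cF_N\varphi(v)-\cF_N\varphi(v_*)\,.
\]
The index is dropped when $N=\infty$. Thus, for $f\in\mathcal{P}$,
\begin{equation}\label{split}
\la Q(f),\varphi\ra=\la f,\cF\varphi\ra+\tfrac12\la f\otimes f,\cK\varphi\ra\,,\qquad \cF_N|\cdot|^r=(\Lambda(r)-1)\,k_N(|v|)\,|v|^r\,,\quad r>0\,.
\end{equation}
The remainder $\cK$ is one power of the larger speed better than $\cF$. To state this, we write $u_+:=\max\{|v|,|v_*|\}$ and $u_-:=\min\{|v|,|v_*|\}$.

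\begin{lemma}\label{L1}
If $\varphi$ is Lipschitz on $B_{2u_+}$ with constant $L$, then
\[
|\cK_N\varphi(v,v_*)|\le C\,L\,k_N(u_+)\,u_-\,.
\]
\end{lemma}

\begin{proof}
By symmetry, we may assume $|v_*|\le|v|$ and $v\ne0$. All velocities involved lie in $B_{2|v|}$. Let $S$ be the similarity \eqref{sim} which sends $v$ to $z$. For $\nu_v$-almost every $y$ we have $|v_*+Sy_i-y_i|\le2|v_*|$, so that
\[
|\Delta\varphi(v,v_*)-\Delta\varphi(v,0)|\le5L|v_*|\,.
\]
Also, $|\Delta\varphi(v,0)|\le2L|v|$ and $|\Delta\varphi(v_*,0)|\le2L|v_*|$. We conclude with \eqref{kN}, which gives $|k_N(|z|)-k_N(|v|)|\le k_N(|v|)|v_*|/|v|$.
\end{proof}

Since $\cF|\cdot|^p=0$, it follows that
\begin{equation}\label{Ap}
A|\cdot|^p=\cK|\cdot|^p\,,\qquad\big|\cK|\cdot|^p\big|\le Cu_+^{\gamma+p-1}u_-\,.
\end{equation}
By \eqref{p}, the formula
\[
P\psi(v):=|v|^{-p}\int\big[|y_1|^p\psi(y_1)+|y_2|^p\psi(y_2)\big]\,\nu_v(\rd y)
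\]
defines a Markov kernel on $\R^d\setminus\{0\}$. It commutes with invertible similarities, its jumps decrease $|v|$, and
\begin{equation}\label{FP}
\cF(|\cdot|^p\psi)=|v|^{p+\gamma}(P\psi-\psi)\,.
\end{equation}

\subsection{Two Weights}

Our estimates rely on two modifications of $|v|^p$, one at large and one at small velocities. For $R,\lambda>0$, let
\[
\Phi_R(v):=\min\{|v|,R\}^p\,,\qquad w(v):=\begin{cases}|v|^2\,,&|v|\le1\,,\\2|v|^p-|v|^{p-1}\,,&|v|>1\,,\end{cases}\qquad w_\lambda:=\lambda^pw(\cdot/\lambda)\,.
\]

\begin{lemma}\label{L2}
For $R>0$ and $f\in\mathcal{P}$ with $M_1(f)<\infty$,
\begin{gather}
cR^p|v|^\gamma\mathbf{1}_{\{|v|\ge2R\}}\le\cF\Phi_R(v)\le R^p|v|^\gamma\mathbf{1}_{\{|v|>R\}}\,,\label{FPhi}\\
\la f\otimes f,|\cK\Phi_R|\ra\le CM_1(f)\int|v|^\gamma\min\{|v|,R\}^{p-1}f(\rd v)\,.\label{KPhi}
\end{gather}
\end{lemma}

\begin{proof}
The function $\cF\Phi_R$ vanishes on $B_R$ by \eqref{p}. For $|v|\ge R$,
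\[
\frac{\cF\Phi_R(v)}{R^p|v|^\gamma}=\int_{\Sp}\Big[\min\Big\{\frac{\alpha|v|}R,1\Big\}^p+\min\Big\{\frac{\beta|v|}R,1\Big\}^p-1\Big]\,b\,\rd n\,.
\]
The right-hand side is a non-decreasing function of $|v|/R$ which is bounded by one, vanishes at $1$, and is positive at $2$. This proves \eqref{FPhi}, while \eqref{KPhi} follows from Lemma~\ref{L1}.
\end{proof}

The second weight transfers the dissipation of energy to distributions whose energy may be infinite.

\begin{lemma}\label{L3}
There is $\delta\in(0,1)$ such that $\la Q(f),w_\lambda\ra\le0$ for all $\lambda>0$ and $f\in\mathcal{P}$ with $M_{p+\gamma}(f)<\infty$ and $M_1(f)\le\delta\lambda$.
\end{lemma}

\begin{proof}
By scaling, we may take $\lambda=1$. If $u_+\le1/2$, then $Aw=A|\cdot|^2\le0$. Next, $w=|v|^p\chi(|v|)$ with $\chi$ increasing, and $\chi'(r)\ge c|v|^{-2}$ for a.e. $r\le|v|$ when $|v|\ge1/2$. Hence \eqref{FP} gives $\cF w\le0$ everywhere and $\cF w(v)\le-c|v|^{\gamma+p-1}$ for $|v|\ge1/2$. By Lemma~\ref{L1},
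\[
Aw(v,v_*)\le(Cu_--c)\,u_+^{\gamma+p-1}\quad\text{ if }u_+>1/2\,.
\]
Therefore
\[
\la f\otimes f,Aw\ra\le(2CM_1(f)-c)\int_{|v|>1/2}|v|^{\gamma+p-1}f(\rd v)\,,
\]
which is non-positive for small $M_1(f)$.
\end{proof}

\subsection{Renewal}

We shall use the renewal theorem in the following form, see \cite[Chapter~XI]{Fel71}. Let $(\xi_i)$ be independent copies of a positive random variable with a density and finite mean $\Gamma$. Then the expected number of partial sums in an interval of unit length is bounded and, for $h\in C_c(\R)$,
\[
\lim_{x\to\infty}\sum_{i\ge0}\mathbb{E}\,h(x-\xi_1-\dots-\xi_i)=\frac1\Gamma\int h\,.
\]

\begin{lemma}\label{L4}
Let $G:=\sum_{i\ge0}P^i$, let $a,\rho>0$, and assume $|g|\le|v|^{-a}\mathbf{1}_{\{|v|\ge\rho\}}$.

\noindent{\bf (a)} We have $|Gg|\le C(a)\rho^{-a}$, and $Gg$ is the only bounded solution to $\psi-P\psi=g$ which vanishes near the origin.

\noindent{\bf (b)} If $g$ is continuous, then
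\[
\lim_{|v|\to\infty}Gg(v)=\frac1{\Gamma|\Sp|}\int g(y)\,|y|^{-d}\,\rd y\,.
\]

\noindent{\bf (c)} If $g\in C_c^1(\R^d\setminus\{0\})$, then $|v||\nabla Gg|$ is bounded.
\end{lemma}

\begin{proof}
Let $(Z_i)$ be the Markov chain with kernel $P$ and $Z_0=v$. Put $\xi_i:=\ln(|Z_{i-1}|/|Z_i|)$ and let $\vartheta_i$ be the angle between $Z_{i-1}$ and $Z_i$. The pairs $(\xi_i,\vartheta_i)$ are independent, with a common law which does not depend on $v$, and $\xi_1>0$ has a density and mean $\Gamma$. The expected number of visits to a dyadic shell is thus bounded, and $Z_i\to0$ almost surely. This gives (a).

By (a) and the Stone-Weierstrass theorem, it suffices to prove (b) for $g(v)=h(|v|)Y(v/|v|)$ with $h\in C_c((0,\infty))$ and $Y$ a spherical harmonic of degree $l$. For $l=0$, this is the renewal theorem. Let $l\ge1$. Given the sequence $(\xi_j,\vartheta_j)_j$ and $Z_{i-1}$, the direction of $Z_i$ is uniform among those forming the angle $\vartheta_i$ with $Z_{i-1}$. By the Funk-Hecke formula,
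\[
P^ig(v)=Y\Big(\frac v{|v|}\Big)\,\mathbb{E}\Big[h(|Z_i|)\prod_{j=1}^i\mathsf{C}_l(\cos\vartheta_j)\Big]\,,
\]
where the normalized zonal polynomial $\mathsf{C}_l$ satisfies $|\mathsf{C}_l|<1$ on $[-1,1]$ outside a finite set. When $Z_1$ is the second fragment $y_2$, we have $\cos\vartheta_1=|v\cdot n|/|v|$, which has a density. Hence $q:=\mathbb{E}|\mathsf{C}_l(\cos\vartheta_1)|<1$ and $|P^ig|\le\|g\|_\infty q^i$. As each $P^ig$ vanishes at infinity, so does $Gg$.

Finally, $Gg(Sv)-Gg(v)=G(g\circ S-g)(v)$ for a similarity $S$ close to $I$. The function $g\circ S-g$ is supported in a fixed annulus and bounded by $C(g)\|S-I\|$, so that (c) follows from (a) and \eqref{sim}.
\end{proof}

We next consider, for $t>0$, solutions to the backward fragmentation equation
\begin{equation}\label{back}
\varphi(s,v)=\varphi(t,v)+\int_s^t(\cF\varphi+\Sigma)(\tau,v)\,\rd\tau\,,\quad s\in[0,t]\,,\qquad\sup_{s\in[0,t]}\|\varphi(s)\|_X<\infty\,.
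\end{equation}
The source $\Sigma$ is always assumed to be measurable, continuous in $v$, and such that
\begin{equation}\label{source}
|\Sigma(s,v)|\le m(s)\,|v|+C_\Sigma|v|^{1+\gamma}\quad\text{ for some }m\in L_1(0,t)\text{ and }C_\Sigma>0\,.
\end{equation}

\begin{lemma}\label{L5}
If $\varphi$ solves \eqref{back} and $\varphi(t)$ has compact support, then there is $\ell\in C([0,t])$ such that
\begin{equation}\label{ell}
\lim_{|v|\to\infty}\ \sup_{s\in[0,t]}\Big|\frac{\varphi(s,v)}{|v|^p}-\ell(s)\Big|=0\,.
\end{equation}
\end{lemma}

\begin{proof}
Here constants may depend on $\varphi$ and $\Sigma$. Let $(V_\tau)_{\tau\ge0}$ be the process which follows the chain $(Z_i)$ and stays at $Z_i$ for an exponential time of rate $|Z_i|^\gamma$. Set
\[
\mathcal{U}\sigma(s,v):=\mathbb{E}\int_0^\infty\sigma(s+\tau,V_\tau)\,\rd\tau\,.
\]
By Lemma~\ref{L4}~(a), for $\rho,K>0$,
\begin{equation}\label{U}
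|\sigma|\le\big(K|v|^{\gamma+1-p}+h(s)\big)\mathbf{1}_{\{|v|\ge\rho\}}\quad\Longrightarrow\quad|\mathcal{U}\sigma|\le CK\rho^{1-p}+\|h\|_{L_1}\,.
\end{equation}

Pick a Lipschitz function $\chi$ which vanishes on $B_1$ and equals one outside $B_2$. Put $\psi:=\chi\varphi/|v|^p$ and extend it to $s>t$ by $\psi(s):=(1+t-s)_+\psi(t)$. Then $\psi$ is bounded. Since $|\cF(\chi\varphi)-\chi\cF\varphi|\le C|v|^\gamma$, the function
\[
\sigma:=-\partial_s\psi-|v|^\gamma(P\psi-\psi)
\]
satisfies $|\sigma|\le C|v|^{1-p}(|v|^\gamma+\tilde m(s))$ with $\tilde m\in L_1(0,\infty)$. It is continuous in $v$ and vanishes for $|v|\le1$ and for $s>t+1$. Variation of constants gives
\[
\psi(s,v)=\int_0^\infty\exp(-|v|^\gamma\tau)\,\big(|v|^\gamma P\psi+\sigma\big)(s+\tau,v)\,\rd\tau\,.
\]
Iterating this identity and using $Z_i\to0$, we find $\psi=\mathcal{U}\sigma$.

Property \eqref{ell} for $\varphi=|v|^p\mathcal{U}\sigma$ is preserved under uniform limits of $\mathcal{U}\sigma$. By \eqref{U}, the part of $\sigma$ in $\{|v|\ge\rho\}$ contributes $O(\rho^{1-p})$, and the rest can be approximated by smooth functions in the norm $\int\sup_v|\cdot|\,\rd s$. We may therefore assume that $\sigma\in C_c^\infty(\R\times(\R^d\setminus\{0\}))$.

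In that case, $U:=\mathcal{U}\sigma$ and $\partial_sU=\mathcal{U}\partial_s\sigma$ are bounded and vanish near $v=0$. They are continuous, because the process started at $Sv$ has the law of $(SV_{\|S\|^\gamma\tau})_{\tau}$. Conditioning on the first jump yields
\[
U-PU=|v|^{-\gamma}(\sigma+\partial_sU)\,.
\]
By Lemma~\ref{L4}, $U(s,v)$ has a limit as $|v|\to\infty$ for each $s$. The bound on $\partial_sU$ makes the convergence uniform on $[0,t]$ and the limit continuous.
\end{proof}

\section{The Flux from Infinity}\label{S3}

By truncation and dominated convergence, \eqref{weak} extends to continuous $\varphi$ with $|\varphi|\le C\la v\ra^r$ whenever
\begin{equation}\label{adm}
M_r(f_0)+M_r(f_t)+\int_0^tM_{r+\gamma}(f_s)\,\rd s<\infty\,.
\end{equation}
We first show that every weak solution satisfies \eqref{adm} for all $r<p$.

\begin{proposition}\label{P1}
Let $f$ be a weak solution. Then $M_p(f_t)$ is locally bounded on $[0,\infty)$, and $M_r(f)\in L_{1,loc}([0,\infty))$ for $0\le r<p+\gamma$. The flux is non-decreasing and left-continuous, and
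\begin{equation}\label{fluxlim}
\Theta(t)=\lim_{R\to\infty}\int_0^t\la f_s,\cF\Phi_R\ra\,\rd s\,,\qquad t\ge0\,.
\end{equation}
\end{proposition}

\begin{proof}
Assume that $M_r(f)$ is locally integrable for some $r\in[1,p]$, as is the case for $r=1$. There are then arbitrarily large $T$ with $M_r(f_T)<\infty$. For $R\ge1$, we have $\Phi_R\le R^{p-r}|v|^r$ and, since $\gamma\le1$,
\[
|v|^\gamma\min\{|v|,R\}^{p-1}\le R^{p-r}(1+|v|^r)\,.
\]
Hence \eqref{weak}, \eqref{split}, and \eqref{KPhi} give
\begin{equation}\label{iter}
\la f_t,\Phi_R\ra+\int_t^T\la f_s,\cF\Phi_R\ra\,\rd s\le C(f,T)\,R^{p-r}\,,\qquad t\in[0,T]\,.
\end{equation}
By \eqref{FPhi}, this implies
\[
\int_0^T\int_{|v|\ge2R}|v|^\gamma f_s(\rd v)\,\rd s\le C(f,T)\,R^{-r}\,.
\]
Summing over dyadic $R$, we obtain $M_{r'}(f)\in L_1(0,T)$ for all $r'<r+\gamma$. After finitely many steps we may take $r=p$. This proves the integrability statement, and letting $R\to\infty$ in \eqref{iter} bounds $M_p(f_t)$.

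We now let $R\to\infty$ in \eqref{weak} with $\varphi=\Phi_R$. The remainder $\cK\Phi_R$ converges pointwise to $A|\cdot|^p$ and is dominated by $Cu_+^{\gamma+p-1}u_-$, which is integrable as $\gamma+p-1\le p$. This yields \eqref{fluxlim}, so that $\Theta$ is non-decreasing. By \eqref{flux} it is also lower semicontinuous, hence left-continuous.
\end{proof}

A test function of order exactly $p$ sees the flux. Below, $\rd\Theta$ is the measure with $\rd\Theta([0,s))=\Theta(s)$.

\begin{proposition}\label{P2}
Let $f$ be a weak solution with flux $\Theta$. If $\varphi$ satisfies \eqref{back} and \eqref{ell} with $\ell\in C([0,t])$, then
\begin{equation}\label{dual}
\la f_t,\varphi(t)\ra-\la f_0,\varphi(0)\ra=\int_0^t\Big[\frac12\la f_s\otimes f_s,\cK\varphi(s)\ra-\la f_s,\Sigma(s)\ra\Big]\rd s+\int_{[0,t)}\ell\,\rd\Theta\,.
\end{equation}
\end{proposition}

\begin{proof}
For $R\ge1$, let $\chi_R:=\min\{1,(R/|v|)^p\}$. The function $\chi_R\varphi$ is bounded, and its time derivative is bounded by a multiple of $\la v\ra^\gamma+m(s)$. As \eqref{adm} holds for $r=\gamma$, we deduce from \eqref{weak} and Fubini's theorem that
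\[
\Big[\la f_s,\chi_R\varphi(s)\ra\Big]_{s=0}^{s=t}=\int_0^t\Big[\frac12\la f_s\otimes f_s,\cK(\chi_R\varphi)\ra-\la f_s,\chi_R\Sigma\ra+\la f_s,\mathcal{C}_R\varphi\ra\Big]\rd s\,,
\]
where
\[
\mathcal{C}_R\varphi(v):=\cF(\chi_R\varphi)(v)-\chi_R(v)\cF\varphi(v)=|v|^\gamma\int\sum_{i=1}^2\big(\chi_R(y_i)-\chi_R(v)\big)\varphi(y_i)\,\nu_v(\rd y)\,.
\]
The norms $\|\chi_R\varphi(s)\|_X$ are bounded uniformly in $R$ and $s$, so that $\cK(\chi_R\varphi)$ is dominated by a multiple of $(1+u_+)^{1+\gamma}u_-$. Since $M_{1+\gamma}(f)\in L_1(0,t)$, dominated convergence applies to all terms but the last.

The operator $\mathcal{C}_R$ is positive because $|y_i|\le|v|$. In addition,
\[
\mathcal{C}_R|\cdot|^p=\cF\Phi_R\,,\qquad0\le\mathcal{C}_R|\cdot|\le2|v|^{1+\gamma}\mathbf{1}_{\{|v|>R\}}\,.
\]
Given $\varepsilon>0$, \eqref{ell} provides $C_\varepsilon$ such that $|\varphi(s,v)-\ell(s)|v|^p|\le\varepsilon|v|^p+C_\varepsilon|v|$. Consequently, by \eqref{fluxlim},
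\[
\limsup_{R\to\infty}\Big|\int_0^t\la f_s,\mathcal{C}_R\varphi(s)-\ell(s)\cF\Phi_R\ra\,\rd s\Big|\le\varepsilon\,\Theta(t)\,.
\]
Finally, \eqref{fluxlim} holds at every time and $\ell$ is continuous, so that $\int_0^t\ell(s)\la f_s,\cF\Phi_R\ra\,\rd s$ converges to $\int_{[0,t)}\ell\,\rd\Theta$.
\end{proof}

As a consequence, the flux can be read off from the tail of the solution.

\begin{proposition}\label{P3}
Let $f$ be a weak solution with flux $\Theta$. For $t>0$ and $g\in C_c(\R^d\setminus\{0\})$,
\[
\lim_{R\to\infty}R^{p+\gamma}\int_0^t\la f_s,g(\cdot/R)\ra\,\rd s=\frac{\Theta(t)}{\Gamma|\Sp|}\int\frac{g(v)}{|v|^{d+\gamma+p}}\,\rd v\,.
\]
\end{proposition}

\begin{proof}
By approximation from above and below, we may assume $g\in C^1_c(\R^d\setminus\{0\})$. Put $\psi:=G(|\cdot|^{-p-\gamma}g)$ and $\varphi_R(v):=|v|^p\psi(v/R)$. By \eqref{FP} and Lemma~\ref{L4}, the time-independent function $\varphi_R$ satisfies \eqref{back} and \eqref{ell} with
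\[
\Sigma=R^{p+\gamma}g(\cdot/R)\,,\qquad\ell=\frac1{\Gamma|\Sp|}\int\frac{g(v)}{|v|^{d+\gamma+p}}\,\rd v\,.
\]
Moreover, $|\varphi_R|+|v||\nabla\varphi_R|\le C(g)|v|^p$, and $\varphi_R$ vanishes on a ball of radius proportional to $R$. Thus the left-hand side of \eqref{dual} and the term involving $\cK$ tend to zero as $R\to\infty$ by dominated convergence, and the claim follows.
\end{proof}

\section{Stationary Cascades}\label{S4}

We denote by $\omega_L$ the uniform probability measure on the sphere $\{|v|=L\}$. Stationary solutions will be built by reinjecting a few particles on such a sphere and sending $L$ to infinity.

\begin{proof}[Proof of Theorem~\ref{T1}]
In the first three steps, $F$ is a stationary solution which is not a Dirac mass, and constants may depend on $F$.

\medskip\noindent{\bf Step~1: Tail.} Proposition~\ref{P3} with $t=1$ is \eqref{tail}. Next, $M_p(F)<\infty$ by Proposition~\ref{P1}, and
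\begin{equation}\label{stat}
\la F,\cF\Phi_R\ra=-\tfrac12\la F\otimes F,\cK\Phi_R\ra\,.
\end{equation}
By Lemma~\ref{L2}, this implies
\begin{equation}\label{upper}
F(\{|v|\ge R\})\le CR^{-p-\gamma}\,,\qquad R>0\,.
\end{equation}
The limit of $R^{p+\gamma}F(\{|v|>R\})$ follows from \eqref{tail} and \eqref{upper}.

\medskip\noindent{\bf Step~2: Positivity of the Flux.} Assume for contradiction that $J=0$, that is, $\la F\otimes F,\cK|\cdot|^p\ra=0$. As $|\cdot|^p-\Phi_R$ vanishes on $B_R$, it follows from \eqref{stat}, Lemma~\ref{L1}, and \eqref{upper} that
\[
\la F,\cF\Phi_R\ra=\tfrac12\la F\otimes F,\cK(|\cdot|^p-\Phi_R)\ra\le C\int_{|v|\ge R/2}|v|^{\gamma+p-1}F(\rd v)\le\frac CR\,.
\]
By \eqref{FPhi}, $M_r(F)<\infty$ for $r<p+1+\gamma$. Since $p>1$, this includes $r=2+\gamma$, and $|v|^2$ is an admissible test function. Then \eqref{diss} gives $\la F\otimes F,|z|^{2+\gamma}\ra=0$, so that $F$ is a Dirac mass, a contradiction.

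\medskip\noindent{\bf Step~3: Density.} The collision frequency $\int|z|^\gamma F(\rd v_*)$ is positive for every $v$. By stationarity, a Borel set $E$ thus satisfies $F(E)=0$ as soon as
\begin{equation}\label{null}
\iiint\mathbf{1}_E(v')\,|z|^\gamma\,b\,\rd n\,F(\rd v_*)F(\rd v)=0\,.
\end{equation}
Fix a unit vector $u$ and $z\ne0$. The map $n\mapsto(z\cdot n)(n\cdot u)$ is analytic and non-constant on $\Sp$, so it sends the surface measure to an absolutely continuous measure. Hence \eqref{null} holds for $E=\{v:v\cdot u\in E_0\}$ whenever $E_0\subset\R$ is a null set. In other words, every one-dimensional projection of $F$ has a density.

Now let $E$ be any Lebesgue null set and fix $v$. For almost every $n$, the set $\{r\in\R:v+rn\in E\}$ is null. For such $n$, we have $v'\notin E$ for $F$-almost every $v_*$, because $v_*\cdot n$ has a density. This gives \eqref{null} and completes the proof of (b).

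\medskip\noindent{\bf Step~4: A Forced Problem.} Let $\eta>0$, $N<\infty$, and $\tau:=(N^\gamma+\eta)^{-1}$. The set of isotropic $F\in\mathcal{P}$ with $M_2(F)\le1$ is convex and narrowly compact. The map
\[
F\mapsto F+\tau\big[Q_N(F)+\eta(\omega_1-F)\big]
\]
is narrowly continuous. It leaves this set invariant, since the loss rate does not exceed $1/\tau$ and $A_N|\cdot|^2\le0$. By the Schauder-Tychonoff theorem it has a fixed point $F$, and the energy balance gives $\la F\otimes F,k_N(|z|)|z|^2\ra\le C\eta$. Letting $N\to\infty$ along a subsequence, we obtain an isotropic $F_\eta\in\mathcal{P}$ with
\[
Q(F_\eta)+\eta(\omega_1-F_\eta)=0\,,\qquad M_{2+\gamma}(F_\eta)\le\la F_\eta\otimes F_\eta,|z|^{2+\gamma}\ra\le C\eta\,,
\]
where we used Jensen's inequality. Clearly $F_\eta\ne\delta_0$. Hence $L:=1/M_1(F_\eta)$ is finite and tends to infinity as $\eta\to0$.

\medskip\noindent{\bf Step~5: Existence.} The image $\tilde F_\eta$ of $F_\eta$ under $v\mapsto Lv$ satisfies
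\[
Q(\tilde F_\eta)+\tilde\eta(\omega_L-\tilde F_\eta)=0\,,\qquad M_1(\tilde F_\eta)=1\,,\qquad\tilde\eta:=\eta L^\gamma\,.
\]
We test this equation with $\Phi_R$. Using Lemma~\ref{L2} and the bounds $M_\gamma(\tilde F_\eta)\le1$ and $\Phi_R\le R^{p-1}|v|$, we get
\[
cR^p\int_{|v|\ge2R}|v|^\gamma\tilde F_\eta(\rd v)+\tilde\eta\min\{L,R\}^p\le(C+\tilde\eta)R^{p-1}\,,\qquad R>0\,.
\]
The choice $R=L$ gives $\tilde\eta\le C/(L-1)$ for $L>1$, so that $\tilde\eta\to0$ as $\eta\to0$. The same inequality then bounds $M_{1+\gamma/2}(\tilde F_\eta)$ uniformly for small $\eta$. Any narrow cluster point $F$ of $(\tilde F_\eta)$ is therefore an isotropic stationary solution with $M_1(F)=1$. It is not a Dirac mass, so its flux is positive by Step~2. Dilating $F$ by $\lambda>0$ yields a stationary solution whose flux is multiplied by $\lambda^{p+\gamma}$, and (a) follows.
\end{proof}

\section{Well-Posedness}\label{S5}

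The difference of two solutions is controlled through the linearized operator
\[
\mathcal{L}_{N,F}\,\varphi(v):=\cF_N\varphi(v)+\int\cK_N\varphi(v,v_*)\,F(\rd v_*)\,.
\]
The next lemma states that it is quasi-dissipative in $X$, uniformly in $N$.

\begin{lemma}\label{L6}
Let $N<\infty$ and $F\in\mathcal{P}$ with $M_1(F)\le K$ and $M_{1+\gamma}(F)<\infty$. Then
\[
\|N^\gamma\varphi+\mathcal{L}_{N,F}\,\varphi\|_X\le\big[N^\gamma+C(K)(1+M_{1+\gamma}(F))\big]\,\|\varphi\|_X\,,\qquad\varphi\in X\,.
\]
\end{lemma}

\begin{proof}
Let $\|\varphi\|_X\le1$ and $m:=1+M_{1+\gamma}(F)$. Applying Lemma~\ref{L1} separately for $|v_*|\le|v|$ and $|v_*|>|v|$, we find
\begin{equation}\label{Kbound}
\int|\cK_N\varphi(v,v_*)|\,F(\rd v_*)\le C|v|\,\big[(1+K)k_N(|v|)+m\big]\,.
\end{equation}
Since $k_N\le N^\gamma$ and $\varphi(0)=W(0)=0$, we also have $|N^\gamma\varphi+\cF_N\varphi|\le N^\gamma W+\cF_NW$. By \eqref{split} and $\Lambda((1+p)/2)>1$,
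\[
\cF_NW(v)\le k_N(|v|)\,|v|\,\big(C-c|v|^{(p-1)/2}\big)\,.
\]
For large $|v|$, the negative term absorbs all terms containing $k_N(|v|)$. Hence
\[
|N^\gamma\varphi+\mathcal{L}_{N,F}\,\varphi|\le N^\gamma W+C(K)\,m\,|v|\le(N^\gamma+C(K)m)\,W\,.
\]

We turn to the Lipschitz constant. For fixed $v_*$, the function $N^\gamma\varphi+\cF_N\varphi+\cK_N\varphi(\cdot,v_*)$ differs by a constant from $\Psi:=N^\gamma\varphi+A_N\varphi(\cdot,v_*)$. It is thus enough to show that
\begin{equation}\label{grad}
|\nabla\Psi|(v)\le N^\gamma\la v\ra+C\la v_*\ra^{1+\gamma}\,,\qquad v\in\R^d\,.
\end{equation}
This is clear at $v=v_*$, where $A_N\varphi$ vanishes to order $1+\gamma$. Let $v\ne v_*$ and $k:=k_N(|z|)$. When $v$ is moved to $\tilde v$, the similarity \eqref{sim} sending $z$ to $\tilde v-v_*$ moves $y_1$ and $y_2$ by at most $\alpha|\tilde v-v|$ and $\beta|\tilde v-v|$, respectively. Together with \eqref{kN}, this gives
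\[
|\nabla\Psi|(v)\le(N^\gamma-k)\la v\ra+k\int_{\Sp}\big(\alpha\la v'\ra+\beta\la v_*'\ra\big)\,b\,\rd n+k\,\frac{|\Delta\varphi(v,v_*)|}{|z|}\,.
\]
Since $\la v'\ra\le\alpha|z|+\la v_*\ra$ and $\la v_*'\ra\le\beta|z|+\la v_*\ra$, we arrive at
\[
|\nabla\Psi|(v)\le N^\gamma\la v\ra+k\Big[-(1-\Lambda(2))\la v\ra+3\la v_*\ra+\frac{|\Delta\varphi(v,v_*)|}{|z|}\Big]\,.
\]
Let $\varepsilon\in(0,1/4]$. If $\la v_*\ra\le\varepsilon\la v\ra$, then $\la v\ra\ge1/\varepsilon$ and $|z|\ge\la v\ra/2$. The bound $|\varphi|\le W$ then gives
\[
\frac{|\Delta\varphi|}{|z|}\le C\la v\ra^{p-1}\le C\varepsilon^{2-p}\la v\ra\,,
\]
and we fix $\varepsilon$ so small that the bracket is negative in this region. If $\la v_*\ra>\varepsilon\la v\ra$, then the Lipschitz bound on $\varphi$ gives $|\Delta\varphi|\le C|z|\la v_*\ra$, while $k\le C\la v_*\ra^\gamma$. This proves \eqref{grad}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
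The necessity of $M_p(f_0)<\infty$ is contained in Proposition~\ref{P1}.

\medskip\noindent{\bf Step~1: Uniqueness.} Let $f$ and $g$ be weak solutions and $t>0$. Put $F_s:=(f_s+g_s)/2$ and $K:=\sup_{s\le t}M_1(F_s)$. By Proposition~\ref{P1}, $m(s):=1+M_{1+\gamma}(F_s)$ is integrable on $(0,t)$. Let $\zeta\in X$ have compact support. For $N<\infty$, Lemma~\ref{L6} shows that Picard iteration produces a solution to
\[
\varphi_N(s)=\exp(-N^\gamma(t-s))\,\zeta+\int_s^t\exp(-N^\gamma(\tau-s))\,\big(N^\gamma+\mathcal{L}_{N,F_\tau}\big)\varphi_N(\tau)\,\rd\tau\,,
\]
the integral being taken pointwise in $v$, and that
\begin{equation}\label{phibound}
\|\varphi_N(s)\|_X\le\|\zeta\|_X\exp\Big(C(K)\int_0^tm(\tau)\,\rd\tau\Big)\,,\qquad s\in[0,t]\,.
\end{equation}
Equivalently, $-\partial_s\varphi_N=\mathcal{L}_{N,F_s}\varphi_N$ with $\varphi_N(t)=\zeta$. By \eqref{Kbound} and \eqref{phibound}, the family $(\varphi_N)$ is locally equicontinuous on $[0,t]\times\R^d$. A subsequence converges locally uniformly to a function $\varphi$ which also satisfies \eqref{phibound}. By Lemma~\ref{L1} and dominated convergence, $\varphi$ solves \eqref{back} with
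\[
\varphi(t)=\zeta\,,\qquad\Sigma(s,v):=\int\cK\varphi(s)(v,v_*)\,F_s(\rd v_*)\,,
\]
and \eqref{source} follows from \eqref{Kbound}. Lemma~\ref{L5} provides $\ell$, with $|\ell(s)|\le2\|\varphi(s)\|_X$.

We now subtract the identities \eqref{dual} for $f$ and $g$. As $\cK\varphi$ is symmetric,
\[
\tfrac12\la f_s\otimes f_s-g_s\otimes g_s,\cK\varphi(s)\ra=\la f_s-g_s,\Sigma(s)\ra\,,
\]
and we are left with
\[
\la f_t-g_t,\zeta\ra=\la f_0-g_0,\varphi(0)\ra+\int_{[0,t)}\ell\,\rd(\Theta_f-\Theta_g)\,.
\]
Any element of $X$ is a pointwise limit of compactly supported ones whose norms are at most $C$ times its own. We thus obtain \eqref{stab}, with a constant depending on $K$ and $\int_0^tm$. In particular, a weak solution is determined by its initial value and its flux.

\medskip\noindent{\bf Step~2: Approximation.} Let $f_0$ and $\Theta$ be as in (b), and extend $\Theta$ by zero to negative times. For $j\ge1$, let $f_0^j$ be the image of $f_0$ under the projection onto $B_j$, and set
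\[
\theta_j(t):=j\,[\Theta(t)-\Theta(t-1/j)]\,,\qquad\eta_j:=j^{-p}\theta_j\,.
\]
Then $\int_0^t\theta_j\le\Theta(t)$ and $\int_0^t\theta_j\to\Theta(t)$ for every $t$. Consider
\begin{equation}\label{forced}
\partial_tf^j=Q(f^j)+\eta_j(t)\,(\omega_j-f^j)\,,\qquad f^j|_{t=0}=f_0^j\,.
\end{equation}
With $Q_N$ in place of $Q$, this is an ordinary differential equation in the space of measures normed by $\int\la v\ra^2\rd|f|$. Its solution stays in $\mathcal{P}$ because the loss rate is bounded. The energy balance bounds the energy and the time integral of $\la f\otimes f,k_N(|z|)|z|^2\ra$ on bounded time intervals, uniformly in $N$. Letting $N\to\infty$ along a subsequence, we obtain a weak solution $f^j$ to \eqref{forced} with $M_2(f^j)$ locally bounded and $M_{2+\gamma}(f^j)$ locally integrable. All continuous test functions of at most quadratic growth are then admissible, and $M_1(f^j)$ is continuous.

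\medskip\noindent{\bf Step~3: Uniform Bounds.} Fix $T>0$. With $\delta$ from Lemma~\ref{L3}, put $K_0:=2M_p(f_0)+2\Theta(T)$ and $\lambda^p:=1+8K_0/\delta^2$. We note that
\[
w_\lambda\le2|v|^p\,,\qquad|v|^p\le\lambda^p+w_\lambda\,,\qquad|v|\le\frac{\delta\lambda}2+\frac2\delta\lambda^{1-p}w_\lambda\,.
\]
The last inequality shows that $\la f^j_t,w_\lambda\ra\le K_0$ implies $M_1(f^j_t)\le3\delta\lambda/4$, and this applies at $t=0$. As long as $M_1(f^j)\le\delta\lambda$, Lemma~\ref{L3} and \eqref{forced} give
\[
\la f^j_t,w_\lambda\ra\le2M_p(f_0)+2\int_0^t\theta_j\,\rd s\le K_0\,,\qquad t\le T\,.
\]
By continuity, this holds on all of $[0,T]$, and $M_p(f^j_t)\le\lambda^p+K_0$ there. Testing \eqref{forced} with $\Phi_R$ and using \eqref{KPhi}, we next bound $\int_0^T\la f^j_s,\cF\Phi_R\ra\,\rd s$ uniformly in $R$ and $j$. By \eqref{FPhi},
\begin{equation}\label{unif}
\sup_{t\le T}M_p(f^j_t)+\int_0^TM_r(f^j_s)\,\rd s\le C(r,T,K_0)\,,\qquad0\le r<p+\gamma\,.
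\end{equation}

\medskip\noindent{\bf Step~4: Existence and Continuous Dependence.} By \eqref{unif} and $\int_0^T\eta_j\to0$, a subsequence of $(f^j)$ converges narrowly at every time to a weak solution $f$ to \eqref{BE}, which also satisfies \eqref{unif}. It remains to identify its flux. Testing \eqref{forced} with $|v|^p$ gives
\[
M_p(f^j_t)-M_p(f_0^j)-\frac12\int_0^t\la f^j_s\otimes f^j_s,A|\cdot|^p\ra\,\rd s=\int_0^t\big(\theta_j-\eta_jM_p(f^j_s)\big)\,\rd s\,.
\]
The right-hand side tends to $\Theta(t)$, and $M_p(f_0^j)\to M_p(f_0)$. By \eqref{unif} with some $r>p$ and \eqref{Ap}, the collision term converges, and $M_p(f^j)\to M_p(f)$ in $L_1(0,T)$. Thus the flux of $f$ equals $\Theta$ almost everywhere. Both functions being left-continuous and zero at $t=0$, they coincide. This proves (a) and (b).

By uniqueness, every weak solution arises from this construction and obeys \eqref{unif}. The constant found in Step~1 therefore has the dependence stated in (c).

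\medskip\noindent{\bf Step~5: Haff's Law.} Let $\Theta=0$, so that $\eta_j=0$. The variance $\mathcal{T}_j:=\frac12\la f^j\otimes f^j,|z|^2\ra$ satisfies $\mathcal{T}_j(0)\le M_2(f_0)$ and, by \eqref{diss} and Jensen's inequality, $\mathcal{T}_j'\le-c\,\mathcal{T}_j^{1+\gamma/2}$. By Proposition~\ref{P1}, test functions of linear growth are admissible for $f$, so $f_t$ has mean zero. Integrating the differential inequality and letting $j\to\infty$ gives the upper bound.

For the lower bound, we test \eqref{BE} with $|v|$. Since $\cF|\cdot|\ge0$, Lemma~\ref{L1} yields
\[
\frac{\rd}{\rd t}M_1(f_t)\ge-CM_\gamma(f_t)M_1(f_t)\ge-CM_1(f_t)^{1+\gamma}\,.
\]
We integrate this inequality and use $M_2\ge M_1^2$ to complete the proof.
\end{proof}

\end{document}
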